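\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\op}{\mathrm{op}}
\begin{document}

\title{\bf Additive derivations on algebras of measurable operators with values in topological bimodules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a von Neumann algebra which is properly infinite or, more generally, whose finite direct summand has property $\Gamma$. We prove that every additive derivation from $M$, from its central extension $mix(M)$, or from the algebra $LS(M)$ of locally measurable operators into an \emph{arbitrary} topological bimodule is linear and continuous. The bimodule need not be locally convex, metrizable, separable or complete. We recover the theorem of Ayupov and Kudaybergenov on the innerness of additive derivations of $mix(M)$, and show that additive derivations from $mix(M)$ into $LS(M\ovt M^{\op})$ are inner as well. In particular, II$_1$ factors with property $\Gamma$ have zero first $L^2$-Betti number. Such continuity is known to fail for free group factors, but we construct a factor without property $\Gamma$ for which it holds.
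\end{abstract}

\begin{center}
{\bf Introduction}
\end{center}

This paper deals with derivations on the algebra $LS(M)$ of locally measurable operators affiliated with a von Neumann algebra $M$, and on its subalgebras. We ask how far the known theorems depend on the space in which the derivation takes its values.

Let $\mathcal A$ be a unital complex algebra and $X$ a unital $\mathcal A$-bimodule. An \emph{additive derivation} is an additive map $D:\mathcal A\to X$ with $D(xy)=D(x)y+xD(y)$. It is \emph{inner} if $D(x)=x\xi-\xi x$ for some $\xi\in X$. When $\mathcal A$ is a topological algebra, we call $X$ a \emph{topological bimodule} if $X$ is a Hausdorff topological vector space and both actions are bilinear and jointly continuous.

By Ringrose's theorem \cite{Ring}, linear derivations from a $C^*$-algebra into a Banach bimodule are continuous. Bimodules of measurable operators are usually not even locally convex, and they have been treated separately. Ayupov and Kudaybergenov \cite[Theorem 3.1]{AK} proved that every additive derivation on the central extension $mix(M)$ of a properly infinite algebra $M$ is inner. Ber, Chilin and Sukochev proved that linear derivations of $LS(M)$ are continuous when $M$ is properly infinite \cite{BCS1}, and that continuous derivations are inner for every $M$ \cite{BCS2}. Ber, Chilin and Levitina \cite{BCL} treated quasi-normed bimodules contained in $LS(M)$. The type II$_1$ case was settled by Ber, Kudaybergenov and Sukochev \cite{BKS}. Finally, Huang, Kudaybergenov and Sukochev \cite{HKS} showed that additive derivations with values in $LS(M)$ are inner whenever $M$ has no finite type I summand.

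In all these theorems the bimodule lies inside $LS(M)$. Outside $LS(M)$ the situation is different. For finite $M$, Popa and Vaes \cite{PV} proved that every \emph{continuous} linear derivation $M\to LS(M\ovt M^{\op})$ is inner; for factors with property $\Gamma$ this is due to Alekseev and Kyed \cite{AlK}. However, Huang, Kudaybergenov, Sukochev and Yan \cite{HKSY} recently constructed non-inner, hence discontinuous, derivations of this kind on the free group factors.

We show that for properly infinite algebras, and also for type II$_1$ algebras with property $\Gamma$, no restriction on the topological bimodule is needed for continuity.

In section 1 we define the uniform Bergman property, which says that the unit ball is generated by expressions of bounded length from some member of any countable exhaustion. For properly infinite algebras it follows from a short diagonal argument.

Section 2 contains the main work. We prove that in an algebra with property $\Gamma$ every element is, up to an operator of small rank, a sum of four commutators $[a,\xi]$, where $a$ and $\xi$ commute with two prescribed matrix algebras. This yields the uniform Bergman property. We also construct a factor without property $\Gamma$ which has it.

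In section 3 we prove the main result, Theorem 3.1, and deduce that the first Connes--Shlyakhtenko $L^2$-Betti number of these II$_1$ factors vanishes. We also discuss the hypothesis. It cannot be weakened to the absence of finite type I summands. We do not obtain a complete description of the factors without property $\Gamma$ for which the theorem holds.

Several ideas come from elsewhere. The uniform Bergman property is a ring version of a property of groups introduced by Bergman \cite{Berg} and studied for unitary groups by Ricard and Rosendal \cite{RR} and by Dowerk \cite{Dow}. Lemma 1.1 is a form of the diagonal argument used there and in \cite{AK,BCS1}. Matrix algebras with almost central diagonals were used in cohomology by Christensen, Pop, Sinclair and Smith \cite{CPSS}. The alternating construction in Proposition 2.3 is modelled on Pettis' theorem and on Dougherty's lemma on locally dense maps (see \cite{King}).

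\begin{center}
\textbf{1. Locally measurable operators and the uniform Bergman property}
\end{center}

Let $M$ be a von Neumann algebra with closed unit ball $M_1$ and center $Z(M)\cong L^\infty(\Omega,\Sigma,\mu)$. For the $*$-algebra $LS(M)$ we refer to \cite{AK,Yead}. The \emph{central extension} $mix(M)$ consists of those $x\in LS(M)$ for which there are orthogonal central projections $z_i$ with supremum $\one$ such that $z_ix\in M$ for all $i$.

Fix a dimension function $d$ on the projections of $M$. For $E\in\Sigma$ of finite measure, $0<\varepsilon<1$ and $\delta>0$, let $V(E,\varepsilon,\delta)$ be the set of $x\in LS(M)$ which admit projections $p\in M$ and $z\in Z(M)$ with
\begin{equation}\label{nbhd}
xp\in M,\qquad \|xp\|\le\varepsilon,\qquad d(zp^\perp)\le\varepsilon z,\qquad \mu(E\cap\{z=0\})\le\delta .
\end{equation}
These sets form a base at zero for the \emph{topology of convergence locally in measure}, which makes $LS(M)$ a topological $*$-algebra \cite{Yead}.

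A \emph{matrix subalgebra} of $M$ is a $*$-subalgebra $A\cong M_n(\mathbb C)$ containing $\one$. We write $A^c=A'\cap M$. If $\{u_\alpha\}$ are the matrix units of $A$, then each $x\in M$ has a unique expansion $x=\sum u_\alpha x_\alpha$ with $x_\alpha\in A^c$. Here $\|x_\alpha\|\le\|x\|$, and $x_\alpha$ commutes with every element that commutes with both $A$ and $x$. Two commuting matrix subalgebras $A,B$ generate a matrix subalgebra $A\vee B$.

Suppose that $M$ is of type II$_1$, with center-valued trace $\Phi$. Let $r(x)$ be the right support of $x\in M$, and put
$$\rk x=\|\Phi(r(x))\|,\qquad \|x\|_2=\|\Phi(x^*x)\|^{1/2},$$
$$N(\varepsilon,\eta)=\{x+y:\ x,y\in M,\ \|x\|\le\varepsilon,\ \rk y\le\eta\}.$$
We shall use the following facts.

a) $\rk(x+y)\le\rk x+\rk y$, $\ \rk(axb)\le\rk x$, and $\|axb\|_2\le\|a\|\,\|x\|_2\|b\|$.

b) If $\|x\|_2\le\varepsilon\sqrt\eta$, then $x\in N(\varepsilon,\eta)$. To see this, cut $x$ by the spectral projection of $|x|$ for $(\varepsilon,\infty)$.

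c) A bounded $\|\cdot\|_2$-Cauchy sequence converges $\sigma$-strongly in $M$.

d) If a bounded sequence with $\rk y_n\le\eta$ converges $\sigma$-strongly to $y$, then $\rk y\le\eta$. Indeed, a weak$^*$ cluster point $f$ of $\one-r(y_n)$ satisfies $0\le f\le\one$, $yf=0$ and $\Phi(f)\ge(1-\eta)\one$.

\medskip

Now let $M$ be arbitrary. For $W\subset M$ let $W^{(l)}$ be the set of values of all expressions built by addition and multiplication from at most $l$ occurrences of elements of $W$. An \emph{exhaustion} of $M$ is an increasing sequence of arbitrary subsets $W_n$ with union $M$. Given an exhaustion and a set $S\subset M$, put
$$\ell(S)=\inf\{l:\ S\subset W_n^{(l)}\ \text{for some }n\}.$$
Finite sets have $\ell=1$, and $\ell(S+T)$ and $\ell(ST)$ are at most $\ell(S)+\ell(T)$.

We say that $M$ has the \emph{uniform Bergman property} if there is a number $L$ such that $\ell(M_1)\le L$ for every exhaustion. In the next three lemmas an exhaustion is fixed.

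\medskip

\textbf{Lemma 1.1.} \emph{Let $S_j$ be nonempty bounded subsets of $M$, and let $a_j,b_j\in M$ satisfy $a_jS_ib_j=\{0\}$ for $i>j$. Then $\ell(a_jS_jb_j)\le4$ for some $j$.}

Proof. Rescaling $S_j$ and $a_j$, we may assume that $S_j\subset2^{-j}M_1$. Suppose the assertion is false. Having chosen $x_1,\dots,x_{j-1}$, take $n_j\ge j$ such that $W_{n_j}$ contains $a_j$, $b_j$ and $y_j=-\sum_{i<j}x_i$. Then take $x_j\in S_j$ with $a_jx_jb_j\notin W_{n_j}^{(4)}$.

The sum $x=\sum_jx_j$ belongs to $W_j\subset W_{n_j}$ for some $j$. For this $j$ we get $a_jx_jb_j=a_j(x+y_j)b_j\in W_{n_j}^{(4)}$, a contradiction. $\blacksquare$

\medskip

\textbf{Lemma 1.2.} \emph{Let $\{e^j_{kl}\}$, $j\in\mathbb N$, be mutually commuting unital systems of $2\times2$ matrix units in $M$, and let $F_j$ be generated by the first $j$ systems. Then $\ell((F_j^c)_1)\le10$ for some $j$.}

Proof. Put $S_j=e^j_{12}(F_j^c)_1$, $a_j=e^j_{11}$ and $b_j=e^j_{21}$. For $i>j$ the set $S_i$ commutes with $F_j$, so $a_jS_ib_j=\{0\}$. By Lemma 1.1, $\ell(e^j_{11}(F_j^c)_1)\le4$ for some $j$. It remains to note that $x=e^j_{11}x+e^j_{21}(e^j_{11}x)e^j_{12}$ for $x\in F_j^c$. $\blacksquare$

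\medskip

\textbf{Lemma 1.3.} \emph{If $M$ is of type} II$_1$\emph{, then there is $\eta>0$ such that}
$$\ell(\{y\in M:\ \|y\|\le9,\ \rk y\le\eta\})\le9 .$$

Proof. Take orthogonal projections $p_j$ with $\Phi(p_j)=2^{-j}\one$. Apply Lemma 1.1 with $S_j=M_1p_j$, $a_j=\one$, $b_j=p_j$, and then with $S_j=p_jM_1$, $a_j=p_j$, $b_j=\one$. We obtain $i,j$ with $\ell(M_1p_i)\le4$ and $\ell(p_jM_1)\le4$.

Put $\eta=2^{-\max(i,j)}$ and fix a partial isometry $v$ with $vv^*\le p_i$, $v^*v\le p_j$ and $\Phi(vv^*)=\eta\one$. If $\|y\|\le9$ and $\rk y\le\eta$, there is a partial isometry $u$ with $uu^*=r(y)$ and $u^*u\le vv^*$. Then
$$y=(9^{-1}yu)(9v)(v^*u^*)\in(M_1p_i)(9v)(p_jM_1).\qquad\blacksquare$$

\textbf{Proposition 1.4.} \emph{If $M$ is properly infinite, then $\ell(M_1)\le4$ for every exhaustion.}

Proof. Take isometries $v_j\in M$ with orthogonal ranges, and apply Lemma 1.1 with $S_j=v_jM_1$, $a_j=v_j^*$ and $b_j=\one$. $\blacksquare$

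\begin{center}
\textbf{2. Von Neumann algebras with property $\Gamma$}
\end{center}

A von Neumann algebra $M$ of type II$_1$ has \emph{property} $\Gamma$ if the following holds. For every $n\in\mathbb N$, finite set $F\subset M$, normal tracial state $\tau$ and $\varepsilon>0$ there are orthogonal equivalent projections $p_1,\dots,p_n$ with sum $\one$ such that $\tau(|[p_i,x]|^2)<\varepsilon$ for all $i$ and all $x\in F$ (cf. \cite{QS}). For factors this is the usual property $\Gamma$, by Dixmier's theorem \cite{Dix}. It holds, for instance, if $M$ is finite and $M\cong M\ovt R$, where $R$ is the hyperfinite II$_1$ factor.

Up to and including Proposition 2.3 we assume that $M$ has property $\Gamma$. The first lemma provides pairs which satisfy the Heisenberg relation up to small rank, and in which one member is almost central.

\medskip

\textbf{Lemma 2.1.} \emph{For every finite index set $I$ and $\eta>0$ there is a constant $C$ with the following property. Given a matrix subalgebra $A$, a finite set $F\subset M$ and $\varepsilon>0$, there are a matrix subalgebra $B\subset A^c$, orthogonal projections $d_i\in B$ with sum $\one$, and elements $t_\alpha\in\operatorname{span}\{d_i\}$ and $s_\alpha\in B$ $(\alpha\in I)$ of norm at most $C$, such that}
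$$[t_\alpha,s_{\alpha'}]=0\quad(\alpha\ne\alpha'),\qquad \rk([t_\alpha,s_\alpha]-\one)\le\eta,$$
$$\Big\|x-\sum_id_ixd_i\Big\|_2\le\varepsilon\quad(x\in F).$$
\emph{In particular, $\|[t_\alpha,x]\|_2\le2C\varepsilon$ for $x\in F$.}

Proof. Take an integer $K\ge1/\eta$. In $M_K(\mathbb C)$ put $t=\operatorname{diag}(1,\dots,K)$, and let $s$ have the entries $s_{ij}=1/(j-i)$ for $i\ne j$ and $s_{ii}=0$. All entries of $1-[t,s]$ equal $1$, so this matrix has rank one. Put $n=K^{|I|}$, and let $t_\alpha,s_\alpha$ be the copies of $t,s$ in the $\alpha$-th factor of $M_n(\mathbb C)=\bigotimes_{\alpha\in I}M_K(\mathbb C)$.

It suffices to find orthogonal projections $d_1,\dots,d_n\in A^c$ with $\Phi(d_i)=\one/n$ and with $\|[d_i,x]\|_2$ arbitrarily small for $x\in F$. Such projections are equivalent in $A^c$, so they form the diagonal of a copy $B\subset A^c$ of $M_n(\mathbb C)$. Moreover, $x-\sum d_ixd_i=\sum[x,d_i]d_i$.

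Enlarge $F$ by the matrix units of $A$. Let $z\ne0$ be a central projection and $\varepsilon'>0$. Property $\Gamma$, applied to a tracial state supported under $z$, gives projections $p_i$ and a nonzero central projection $z'\le z$ with $z'\Phi(|[p_i,x]|^2)\le\varepsilon'$ for all $i$ and $x\in F$. Mixing over a maximal orthogonal family of such $z'$, we obtain partitions of unity $\{p_i^k\}_{i=1}^n$ with $\Phi(p_i^k)=\one/n$ and $\|[p_i^k,x]\|_2\to0$ as $k\to\infty$.

Put $h_k=\sum_i i\,p_i^k$, and let $h_k'\in A^c$ be the average of $uh_ku^*$ over the unitary group of $A$. Then $\|h_k-h_k'\|_2\to0$. Let $q_i^k\in A^c$ be the spectral projection of $h_k'$ for $(i-\frac12,i+\frac12]$. Bounded $\|\cdot\|_2$-null sequences form a closed ideal in $\ell^\infty(\mathbb N,M)$. Enclosing the indicator of this interval between two continuous functions that agree with it on the integers, we therefore get $\|q_i^k-p_i^k\|_2\to0$. In particular, $\Phi(q_i^k)\to\one/n$ in norm.

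The algebra $A^c$ is of type II$_1$ with center $Z(M)$. So we can shrink each $q_i^k$ to a projection of trace $\min(\Phi(q_i^k),\one/n)$, and then distribute the remainder so that all traces become $\one/n$. For large $k$ the resulting projections are as required. $\blacksquare$

\medskip

Fix two commuting matrix subalgebras $A_0$ and $A_1$. A quadruple $w=(a,\xi,b,\zeta)$ of elements of norm less than $1$ is called \emph{admissible} if $\xi,\zeta\in A_0^c$, and $a,b$ lie in some matrix subalgebra $A$ with $A_0\subset A\subset A_1^c$. Put
$$G(w)=[a,\xi]+[b,\zeta].$$
The distance between two quadruples is the largest $\|\cdot\|_2$-distance between their coordinates. For admissible quadruples $\|G(w)-G(w')\|_2\le8\operatorname{dist}(w,w')$.

An admissible $w$ is called \emph{$(\delta,\eta,\rho)$-flexible} if for every $x\in M$ with $\|x\|\le\rho$ and every $\varepsilon>0$ there is an admissible $w'$ with
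$$\operatorname{dist}(w,w')\le\delta,\qquad G(w')-G(w)-x\in N(\varepsilon,\eta).$$

\textbf{Lemma 2.2.} \emph{Let $w$ be admissible and $\delta,\eta>0$. Then there are $\rho>0$ and a $(\delta,\eta,\rho)$-flexible quadruple at distance at most $\delta$ from $w$.}

Proof. We shall obtain $x$ as a term of second order in a perturbation. The term of first order will be cancelled by means of coefficients which are stored in $\zeta$ beforehand.

Let $w=(a,\xi,b,\zeta)$, and let $A$ be as in the definition. Denote the matrix units of $A$ by $\{u_\alpha\}_{\alpha\in I}$ and those of $A_0$ by $\{v_\beta\}_{\beta\in J}$. Put $\eta'=\eta/(2|I|(1+|J|))$.

\emph{Step 1.} Apply Lemma 2.1 with the index set $I\times J$, the number $\eta'$, the algebra $A\vee A_1$, the set $\{\xi,\zeta\}$ and the tolerance $\delta/2$. We obtain $B$, $d_i$, $t_{\alpha\beta}$ and $s_{\alpha\beta}$. Replace $\xi$ and $\zeta$ by $\sum d_i\xi d_i$ and $\sum d_i\zeta d_i$. They move by at most $\delta/2$, remain in the open unit ball of $A_0^c$, and now commute with all $t_{\alpha\beta}$. Expand
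$$[u_\alpha,\xi]=\sum_\beta v_\beta c_{\alpha\beta},\qquad c_{\alpha\beta}\in A_0^c .$$
The coefficients $c_{\alpha\beta}$ also commute with all $t_{\alpha'\beta'}$. Put
$$\zeta_1=\zeta+\theta\sum_{\alpha,\beta}c_{\alpha\beta}s_{\alpha\beta}\in A_0^c,$$
where $\theta>0$ is so small that $\|\zeta_1\|<1$ and $\|\zeta_1-\zeta\|\le\delta/2$. Then $w_1=(a,\xi,b,\zeta_1)$ is admissible, it lies within $\delta$ of the original quadruple, and
\begin{equation}\label{read}
[t_{\alpha\beta},\zeta_1]=\theta\,c_{\alpha\beta}[t_{\alpha\beta},s_{\alpha\beta}].
\end{equation}
We show that $w_1$ is flexible.

\emph{Step 2.} Let $x=\sum u_\alpha x_\alpha$ with $x_\alpha\in A^c$, and let $\varepsilon'>0$. Apply Lemma 2.1 with the index set $I$, the number $\eta'$, the algebra $A\vee A_1\vee B$, the set $\{x_\alpha\}\cup\{\xi,\zeta_1\}$ and the tolerance $\varepsilon'$. Denote the resulting algebra by $B'$ and the pairs by $(p_\alpha,q_\alpha)$, where $p_\alpha$ is the almost central member. Their norms are bounded by a constant $C$ which depends neither on $x$ nor on $\varepsilon'$. Put
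$$h=\sum_\alpha u_\alpha p_\alpha,\qquad k=\sum_\alpha x_\alpha q_\alpha,\qquad g=-\theta^{-1}\sum_{\alpha,\beta}v_\beta t_{\alpha\beta}p_\alpha,$$
$$w'=(a+\lambda h,\ \xi+\lambda^{-1}k,\ b+\lambda g,\ \zeta_1).$$
Here $k\in A^c\subset A_0^c$, while $h$ and $g$ lie in the matrix subalgebra $A\vee B\vee B'\subset A_1^c$.

The norms of $h$ and $g$ are bounded independently of $x$ and $\varepsilon'$, and $\|k\|\le C|I|\,\|x\|$. Hence we can fix first $\lambda>0$ and then $\rho>0$ so that, whenever $\|x\|\le\rho$, the quadruple $w'$ is admissible and $\operatorname{dist}(w_1,w')\le\delta$ for every $\varepsilon'$.

\emph{Step 3.} Since $[a,k]=0$, we have
$$G(w')-G(w_1)=[h,k]+\lambda[h,\xi]+\lambda[g,\zeta_1].$$
Using $[u_\alpha,k]=0$, $[v_\beta,\zeta_1]=0$ and \eqref{read}, we find
\begin{align*}
[h,k]&=\sum_\alpha u_\alpha x_\alpha[p_\alpha,q_\alpha]+\sum_{\alpha,\alpha'}u_\alpha[p_\alpha,x_{\alpha'}]q_{\alpha'},\\
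[h,\xi]&=\sum_{\alpha,\beta}v_\beta c_{\alpha\beta}p_\alpha+\sum_\alpha u_\alpha[p_\alpha,\xi],\\
[g,\zeta_1]&=-\sum_{\alpha,\beta}v_\beta c_{\alpha\beta}[t_{\alpha\beta},s_{\alpha\beta}]p_\alpha-\theta^{-1}\sum_{\alpha,\beta}v_\beta t_{\alpha\beta}[p_\alpha,\zeta_1].
\end{align*}
The second sum in each line tends to zero in $\|\cdot\|_2$ as $\varepsilon'\to0$. By b), for small $\varepsilon'$ the total contribution of these three sums lies in $N(\varepsilon,\eta/2)$. The first sums contribute
$$x+\sum_\alpha u_\alpha x_\alpha([p_\alpha,q_\alpha]-\one)-\lambda\sum_{\alpha,\beta}v_\beta c_{\alpha\beta}([t_{\alpha\beta},s_{\alpha\beta}]-\one)p_\alpha .$$
This differs from $x$ by an element of rank at most $|I|(1+|J|)\eta'=\eta/2$. Thus $G(w')-G(w_1)-x\in N(\varepsilon,\eta)$. $\blacksquare$

\medskip

The next proposition removes the error $\varepsilon$.

\medskip

\textbf{Proposition 2.3.} \emph{Let $A_0,A_1$ be commuting matrix subalgebras and let $\eta>0$. There is $\rho>0$ such that every $x\in M$ with $\|x\|\le\rho$ can be written as}
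$$x=\sum_{i=1}^4[a_i,\xi_i]+y,\qquad a_i\in(A_1^c)_1,\quad \xi_i\in(A_0^c)_1,\quad \|y\|\le9,\quad\rk y\le\eta .$$

Proof. Put $\eta_n=2^{-n-2}\eta$ and $\sigma_n=2\sum_{0\le i<n}\eta_i\le\eta$. Lemma 2.2, applied to the zero quadruple, gives a $(\delta_0,\eta_0,\rho_0)$-flexible quadruple $w_0$ with $\delta_0=1$ and $\rho_0\le1$. Put $\rho=\rho_0/2$, and let $\|x\|\le\rho$.

We construct positive numbers $\delta_n,\rho_n\le2^{-n}$, a $(\delta_n,\eta_n,\rho_n)$-flexible quadruple $w_n$ and an admissible quadruple $w_n'$ such that
\begin{equation}\label{inv}
y_n:=(-1)^nx+G(w_n')-G(w_n)\in N(\rho_n/2,\sigma_n).
\end{equation}
For $n=0$ take $w_0'=w_0$.

Suppose that \eqref{inv} holds for $n$. Choose $\delta_{n+1}\le2^{-n-1}$ with $8\delta_{n+1}\le\rho_n\sqrt{\eta_n}/2$. Lemma 2.2 gives $\rho_{n+1}\le2^{-n-1}$ and a $(\delta_{n+1},\eta_{n+1},\rho_{n+1})$-flexible quadruple $w_{n+1}$ within $\delta_{n+1}$ of $w_n'$. By b) and \eqref{inv},
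$$(-1)^nx+G(w_{n+1})-G(w_n)=x'+y',\qquad\|x'\|\le\rho_n,\quad\rk y'\le\sigma_n+\eta_n .$$
Since $w_n$ is flexible, there is an admissible $w_{n+1}'$ within $\delta_n$ of $w_n$ with
$$G(w_{n+1}')-G(w_n)-x'\in N(\rho_{n+1}/2,\eta_n).$$
Subtracting $y'$ from this element gives $y_{n+1}$. So \eqref{inv} holds for $n+1$.

By construction $\operatorname{dist}(w_n,w_{n+2})\le\delta_n+\delta_{n+2}$ and $\operatorname{dist}(w_n',w_{n+1})\le\delta_{n+1}$. By c), the sequences $w_{2n}$ and $w_{2n}'$ converge $\sigma$-strongly to quadruples $w$ and $w'$, whose coordinates lie in the closed unit balls of $A_1^c$ and $A_0^c$. Hence $y_{2n}$ converges $\sigma$-strongly to $y=x+G(w')-G(w)$, and $\|y\|\le9$. As $\rho_n\to0$, \eqref{inv} and d) give $\rk y\le\eta$. Finally, $x=G(w)-G(w')+y$. $\blacksquare$

\medskip

\textbf{Theorem 2.4.} \emph{Let $M$ be a von Neumann algebra whose finite direct summand is zero or has property $\Gamma$. Then $M$ has the uniform Bergman property, with $L=174$.}

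Proof. Fix an exhaustion, and suppose first that $M$ is finite. Since $M$ is of type II$_1$, it contains an infinite sequence of commuting unital copies of $M_2(\mathbb C)$. Apply Lemma 1.2 separately to the copies with odd and with even numbers. We get commuting matrix subalgebras $A_0,A_1$ with $\ell((A_i^c)_1)\le10$ for $i=0,1$.

Take $\eta$ from Lemma 1.3 and $\rho$ from Proposition 2.3. Each commutator $a\xi+\xi(-a)$ contributes at most $40$ to the length, so $\ell(\rho M_1)\le4\cdot40+9$. Multiplying by $\rho^{-1}\one$, we get $\ell(M_1)\le170$.

In general, intersect the exhaustion with the finite summand and with the properly infinite summand, and use Proposition 1.4. $\blacksquare$

\medskip

Property $\Gamma$ is not necessary for this conclusion.

\medskip

\textbf{Proposition 2.5.} \emph{There is a} II$_1$ \emph{factor, with non-separable predual, which has the uniform Bergman property and does not have property $\Gamma$.}

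Proof. Let $P$ be a tracial von Neumann algebra. Let $P_1=P*C_2$, where $C_2$ is generated by free Haar unitaries $b_u$ indexed by the unitaries $u\in P$. The assignment $b_u\mapsto ub_u$ defines a trace-preserving automorphism of $P_1$ that fixes $P$. So we also have $P_1=P*C_1$, where $C_1$ is generated by the elements $ub_u$. Put
$$P_2=P_1*_{C_1}(C_1\ovt R),\qquad P^+=P_2*_{C_2}(C_2\ovt R).$$
Each unitary $u=(ub_u)b_u^*$ of $P$ lies in $(C_1)_1(C_2)_1$, and each $C_i$ commutes with a unital copy of $R$ in $P^+$.

Call a Hilbert $P$--$Q$ bimodule \emph{coarse} if it embeds into a multiple of $L^2(P)\otimes L^2(Q)$. This property is preserved by restriction to subalgebras and by relative tensor multiplication on the right. We claim that $L^2(P^+)\ominus L^2(P)$ is a coarse $P$--$P$ bimodule.

By freeness, $L^2(P_1)\ominus L^2(P)$ is coarse over $P$--$P$, and $L^2(P_1)$ is coarse over $P$--$C_i$ for $i=1,2$. The space $L^2(P_2)\ominus L^2(P_1)$ has the form $L^2(P_1)\otimes_{C_1}H$, so it is coarse over $P$--$P_1$. Hence $L^2(P_2)$ is coarse over $P$--$C_2$. It follows that $L^2(P^+)\ominus L^2(P_2)$, which has the form $L^2(P_2)\otimes_{C_2}H'$, is coarse over $P$--$P_2$. This proves the claim.

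Put $Q_0=L(\mathbb F_2)$ and $Q_{\alpha+1}=Q_\alpha^+$, and take tracial inductive limits at limit ordinals. Let $M=Q_{\omega_1}$. By the claim, $L^2(M)\ominus L^2(Q_0)$ is coarse over $Q_0$--$Q_0$. So the representation of $\mathbb F_2$ on it by conjugation embeds into a multiple of the regular representation. Since $\mathbb F_2$ is not inner amenable, the conjugation representation on $L^2(M)\ominus\mathbb C\one$ has no almost invariant vectors. Therefore $M$ is a II$_1$ factor without property $\Gamma$.

Fix an exhaustion of $M$ and $\alpha<\omega_1$. By Lemma 1.2 the unitary group of $Q_\alpha$ has length at most $20$. Every contraction is half the sum of four unitaries, so $\ell((Q_\alpha)_1)\le81$.

If $\ell(M_1)>81$, choose $x_n\in M_1\setminus W_n^{(81)}$ for every $n$. Every countable subset of $M$ lies in some $Q_\alpha$ with $\alpha<\omega_1$, and we arrive at a contradiction. $\blacksquare$

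\begin{center}
\textbf{3. Additive derivations with values in topological bimodules}
\end{center}

The space $LS(M\ovt M^{\op})$ is a bimodule over $M$, and by mixing also over $mix(M)$, with the actions $x\cdot\xi\cdot y=(x\otimes y^{\op})\xi$. We can now state our main result.

\medskip

\textbf{Theorem 3.1.} \emph{Let $M$ be a von Neumann algebra whose finite direct summand is zero or has property $\Gamma$. More generally, let $M$ have the uniform Bergman property. Then:}

i) \emph{every additive derivation from $M$, with the norm topology, into a topological $M$-bimodule is linear and continuous;}

ii) \emph{if $\mathcal A$ is any algebra with $M\subset\mathcal A\subset LS(M)$, carrying the topology of convergence locally in measure, then every additive derivation from $\mathcal A$ into a topological $\mathcal A$-bimodule is linear and continuous;}

iii) \emph{every additive derivation from $mix(M)$ into $LS(M\ovt M^{\op})$ is inner, and so is every additive derivation of $mix(M)$ or of $LS(M)$ into itself.}

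\medskip

The last assertion of iii) contains \cite[Theorem 3.1]{AK}. That assertion is also covered by \cite{HKS}, and it is included to show how the earlier theorem follows from ii).

We prepare the proof with two lemmas.

\medskip

\textbf{Lemma 3.2.} \emph{Let $M$ have the uniform Bergman property. Then every ring homomorphism $\varphi$ from $M$ into a topological algebra with jointly continuous multiplication is norm continuous.}

Proof. Let $L$ be the constant in the definition, and let $U$ be a neighborhood of zero. Choose a balanced neighborhood $U'$ such that the sum of $2^L$ copies of $U'$ lies in $U$. Then choose a balanced neighborhood $V$ such that all products of at most $L$ elements of $V$ lie in $U'$.

The sets $W_n=\varphi^{-1}(nV)$ form an exhaustion, so $M_1\subset W_n^{(L)}$ for some $n$. Each element of $W_n^{(L)}$ is a sum of at most $2^L$ products of at most $L$ elements of $W_n$. Hence $\varphi(M_1)\subset n^LU$. Since $\varphi$ is $\mathbb Q$-linear, $\varphi(n^{-L}M_1)\subset U$. $\blacksquare$

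\medskip

The second lemma requires no topology on the module.

\medskip

\textbf{Lemma 3.3.} \emph{Let $M$ be properly infinite and let $\mathcal P$ be a unital $C^*$-algebra. Let $\pi,\pi':M\to\mathcal P$ be a unital $*$-homomorphism and a unital $*$-antihomomorphism with commuting ranges. Let $X$ be any unital left $\mathcal P$-module, regarded as an $M$-bimodule by $x\cdot\xi\cdot y=\pi(x)\pi'(y)\xi$. Then every additive derivation $D:M\to X$ is inner.}

Proof. Put $\partial(x)=\pi(x)-\pi'(x)$. If $x$ and $y$ commute, then $D(xy)=D(yx)$ gives
\begin{equation}\label{comm}
\partial(x)D(y)=\partial(y)D(x).
\end{equation}
Write $M\cong B_1\ovt B_2\ovt B_3\ovt M$ with $B_i=B(\ell^2)$, and put $B_i^c=B_i'\cap M$. For each $i$ choose isometries $s_1,s_2\in B_i$ with orthogonal ranges, and put
$$T_i=\sum_{k=1}^2\pi(s_k^*)\partial(s_k)=2\cdot\one-K,\qquad K=\sum_{k=1}^2\pi(s_k^*)\pi'(s_k).$$
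Since $KK^*=\sum_k\pi'(s_k^*s_k)=2\cdot\one$, we have $\|K\|=\sqrt2$, so $T_i$ is invertible. Let
$$\xi_i=T_i^{-1}\sum_k\pi(s_k^*)D(s_k).$$
For $x\in B_i^c$ the element $\partial(x)$ commutes with $T_i$ and with $\pi(s_k^*)$. Hence \eqref{comm} gives $D(x)=\partial(x)\xi_i$.

In particular, $\partial(x)(\xi_1-\xi_3)=0$ for $x\in B_2$. Thus $T_2(\xi_1-\xi_3)=0$, and $\xi_1=\xi_3$. So the derivation $x\mapsto D(x)-\partial(x)\xi_1$ vanishes on $B_1^c$ and on $B_3^c$.

These two algebras generate $M$ as a ring. Indeed, let $e$ be a minimal projection of $B_1$, and let $v\in B_1\ovt B_2\subset B_3^c$ be an isometry with $vv^*=e$. For $x\in M$ we have $vxv^*=ex'$ with $x'\in B_1^c$, and then $x=v^*x'v$. $\blacksquare$

\medskip

\textbf{Proof of Theorem 3.1.} By Theorem 2.4 we may assume that $M$ has the uniform Bergman property.

i) Let $D:M\to X$ be an additive derivation. The space $M\oplus X$ with the product $(x,\xi)(y,\zeta)=(xy,x\zeta+\xi y)$ is a topological algebra, and $x\mapsto(x,D(x))$ is a ring homomorphism. By Lemma 3.2, $D$ is continuous, and therefore real-linear. Since $0=D(-\one)=2iD(i\one)$, it vanishes on $\mathbb C\one$. By the Leibniz rule it is complex-linear.

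ii) Let $D:\mathcal A\to X$ be an additive derivation. The norm topology is finer than the topology of convergence locally in measure, so i) applies to $D|_M$. In particular $D(\mathbb C\one)=0$, and $D$ is linear.

Let $U$ be a neighborhood of zero in $X$. Choose a neighborhood $Y$ of zero in $X$ and a set $V=V(E,\varepsilon,\delta)\cap\mathcal A$ such that
$$YV\subset U,\qquad VY\subset U,\qquad D(\varepsilon M_1)\subset U.$$
Let $x\in V$ and take $p,z$ as in \eqref{nbhd}. Put $q=p^\perp$, and let $f$ be the left support of $xq$. Since $f\precsim q$, all scalar multiples of $q$ and of $f$ belong to $V$. Since $Y$ is absorbing, it follows that $Xq\subset U$ and $fX\subset U$. Consequently
$$D(x)=D(xp)+D(xq)\,q+f\,xq\,D(q)\in U+U+U .$$
This proves that $D$ is continuous.

iii) Let $X=LS(M\ovt M^{\op})$, and let $D:mix(M)\to X$ be an additive derivation. Let $z_1M$ and $z_2M$ be the finite and the properly infinite summand of $M$. Then $D|_M$ is the sum of the four derivations $D_{ij}(x)=z_i\cdot D(x)\cdot z_j$.

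For $i\ne j$ the identity $D(z_ix)=D(xz_i)$ shows that $D_{ij}$ is inner, implemented by $z_i\cdot D(z_i)\cdot z_j$. The derivation $D_{ii}$ vanishes on $z_i^\perp M$ and takes values in $LS(z_iM\ovt(z_iM)^{\op})$. By Lemma 3.3, $D_{22}$ is inner.

By i), $D_{11}$ is linear, and it is continuous from the norm topology to the measure topology. The theorem of Popa and Vaes \cite[Theorem 1]{PV} states that, for any finite von Neumann algebra $Q$, every such derivation from $Q$ into the algebra of operators affiliated with $Q\ovt Q^{\op}$ is inner. So $D_{11}$ is inner.

Subtracting an inner derivation, we may now assume that $D|_M=0$. If $x\in mix(M)$ and $z$ is a central projection with $zx\in M$, then $(z\otimes\one)D(x)=D(zx)=0$. These projections have supremum $\one$, so $D(x)=0$.

Finally, let $\mathcal A$ be $mix(M)$ or $LS(M)$. By ii), every additive derivation of $\mathcal A$ is linear and continuous. By \cite[Sections 4 and 5]{BCS2}, every linear derivation of an $EW^*$-algebra with bounded part $M$ that is continuous for the topology of convergence locally in measure is inner. Both $mix(M)$ and $LS(M)$ are such algebras. $\blacksquare$

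\medskip

For a II$_1$ factor $M$, Thom \cite[Section 3]{Thom} identified the first $L^2$-Betti number $\beta_1^{(2)}(M)$ of Connes and Shlyakhtenko \cite{CS} with the dimension of the module of all linear derivations $M\to LS(M\ovt M^{\op})$ modulo the inner ones. Theorem 3.1 and Proposition 2.5 therefore give the following.

\medskip

\textbf{Corollary 3.4.} \emph{Every} II$_1$ \emph{factor $M$ with property $\Gamma$ has $\beta_1^{(2)}(M)=0$. There is also a} II$_1$ \emph{factor without property $\Gamma$ for which $\beta_1^{(2)}(M)=0$.}

\medskip

\textbf{Remark.} If $M$ has a finite type I summand, then i) fails. In this case there is a unital $*$-homomorphism of $M$ onto some $M_n(\mathbb C)$, and we can compose it with a nonzero additive derivation of the field $\mathbb C$, applied entrywise.

Excluding such summands is not enough. For $M=L(\mathbb F_n)$, $2\le n<\infty$, it is proved in \cite{HKSY} that there are derivations $M\to LS(M\ovt M^{\op})$ with arbitrary prescribed values on a free semicircular generating family. One that takes the values $0$ and $\one$ on two generators is not inner, and so it is discontinuous by \cite{PV}. Thus the free group factors do not have the uniform Bergman property. By Proposition 2.5, both behaviours occur among factors without property $\Gamma$. We do not know whether a II$_1$ factor with separable predual which satisfies i) must have property $\Gamma$.

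Finally, ``continuous'' cannot be replaced by ``inner'' in i), even for properly infinite $M$, because $B(\ell^2)$ is not an amenable Banach algebra.

\end{document}
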